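\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\Hy}{{\mathbb H}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{On distinct distances in spheres and hyperbolic spaces of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rudnev and Selig proved that $N$ points in $\Sp^2$ or $\Hy^2$ determine $\Omega(N/\log N)$ distinct distances. We take up the same question in $\Sp^d$ and $\Hy^d$, and show that $N$ points determine
$$\Omega_d\left(N^{2/(d-1+Cd^{-1/3})}\right)$$
distances, where $C$ is an absolute constant. Lattice examples have $O_d(N^{2/(d-1)})$ distances, so the exponent is sharp up to the term $Cd^{-1/3}$. For large $d$ the best previous exponent on $\Sp^d$ was $2/(d+1)$, inherited from $\R^{d+1}$. Ours exceeds even the optimal exponent $2/d$ of $\R^d$: in high dimension, nonzero constant curvature forces polynomially more distances than a flat grid of the same dimension has.
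\end{abstract}

\maketitle

\section{Introduction}
Guth and Katz \cite{GK}, building on work of Elekes and Sharir \cite{ES}, showed that $N$ points in $\R^2$ determine $\Omega(N/\log N)$ distances. Tao \cite{Tb} observed that the argument should carry over to the sphere and the hyperbolic plane. Rudnev and Selig \cite[Theorem 2]{RS} gave a complete proof for both, by mapping pairs of points to the Klein quadric. So in dimension two the three geometries of constant curvature share the exponent $1$.

In $\R^d$, $d\geq 3$, the grid has $O_d(N^{2/d})$ distances. After work of Aronov, Pach, Sharir and Tardos \cite{APST} and of Solymosi and Vu \cite{SV}, the lower bound $N^{2/3-o(1)}$ in $\R^3$ was proved by Tidor, Yu and Zakharov \cite{TYZ}. A recent preprint of OpenAI \cite{O} proves $\Omega_d(N^{2/d})$ for all $d\geq3$.

Much less is known in the curved spaces. The best constructions in $\Sp^d$ and $\Hy^d$, recalled in the Appendix, have $O_d(N^{2/(d-1)})$ distances. The problem for $\Sp^d$ appears in Sheffer's survey \cite{Sh}, which records no lower bound in high dimension other than that of the ambient space $\R^{d+1}$. By \cite{O} this is now $\Omega_d(N^{2/(d+1)})$. We know of no better bound for $\Hy^d$ when $d$ is large. Note that an argument which treats the three geometries alike, as the Elekes--Sharir framework does, cannot get past the exponent $2/d$, because of the flat grid. We show how to use the curvature to pass it, and to come close to $2/(d-1)$.

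\medskip
Here is an outline. Suppose that $D^\beta$ points on a sphere in $\R^m$ have $D$ dot products, with $\beta$ close to $m/2$. A point-hyperplane incidence bound, applied to perpendicular bisectors, shows that there are few differences between the points. It follows that the dot products are nearly closed under addition. We then take random points $x_0,\ldots,x_r,y_0,\ldots,y_r$ and estimate from below the information in the matrix $(x_i\cdot y_j)$, one entry at a time. For general vectors this would give $2\beta\leq m$. On a sphere, however, the differences $x_i-x_0$ confine $x_0$ to a flat of codimension $r$. This saves $r$ dimensions in each entry of one row, and likewise of one column, which improves the result to roughly $2\beta\leq m-2$.

Several ingredients have precedents. Counting isosceles triangles by their bisectors goes back to Szemer\'edi, see \cite{E,LSZ}. Our incidence bound is a multiscale version of an argument of Elekes and T\'oth \cite{ET}. Few distances were linked to additive structure, for Cartesian products, in \cite{H,RZ}. The sumset inequalities we use are pointwise forms of those in \cite{KV,Te}. The only result quoted without proof is Matou\v sek's partition theorem.

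\medskip
We write $\Delta(S)$ for the set of nonzero distances in $S$. Constants in $O$, $\Omega$, $\ll$, $\gg$ are absolute, unless a subscript says otherwise. A flat is an affine subspace, and $\vec F$ is the direction space of a flat $F$.

\section{Main results}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that for every $d\geq 3$ and every set $S$ of $N\geq2$ points in $\Sp^d$ or $\Hy^d$,
$$|\Delta(S)|\gg_d N^{2/(d-1+Cd^{-1/3})}.$$
\end{theorem}

For either space, let $\sigma_d$ be the supremum of the exponents $\sigma$ such that $|\Delta(S)|\gg_{d,\sigma}N^\sigma$ for all $S$. The bounds known before confined $\sigma_d$, for the sphere, to the interval from $2/(d+1)$ to $2/(d-1)$, that is to $2/d\pm 2/d^2$ up to terms of order $d^{-3}$. Theorem \ref{main} and the examples in the Appendix determine the second term.

\begin{corollary}
For both $\Sp^d$ and $\Hy^d$,
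$$\sigma_d=\frac2d+\frac2{d^2}+O(d^{-7/3}).$$
In particular, for all large $d$, any $N$ points in either space determine $\Omega_d(N^{2/d+1/d^2})$ distances, whereas $N$ points in $\R^d$ may determine only $O_d(N^{2/d})$.
\end{corollary}

Equivalently, for fixed $d$ and $s\to\infty$, the largest $s$-distance set in $\Sp^d$ or $\Hy^d$ has size $s^{(d-1)/2+O(d^{-1/3})}$.

\medskip
The statement one would like is $\sigma_d=2/(d-1)$ for every $d\geq 3$. We do not prove it, for any $d$. We have not computed $C$, and Theorem \ref{main} is of interest only for large $d$. It does not improve the bound of \cite{RS} in dimension two.

\section{Rich flats and dot products}

\subsection{Background}
We realise $\Sp^d$ as $\{x\in\R^{d+1}:x\cdot x=1\}$, and $\Hy^d$ as one sheet of the same set, the dot product now having signature $(1,d)$. The product $x\cdot y$ is the cosine, respectively the hyperbolic cosine, of the distance. So it takes $D=|\Delta(S)|+1$ values on $S\times S$. In both cases \emph{the form is non-degenerate on the linear span of any subset of the space}. In particular, a point of $S$ is determined by its products with at most $d+1$ fixed points of $S$, and $N\leq D^{d+1}$.

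Fix $d$ and a sequence of sets $S$ with
$$D\to\infty,\qquad \log_D N\to\beta.$$
To prove Theorem \ref{main} it suffices to show that
\begin{equation}\label{goal}
2\beta\leq d-1+O(d^{-1/3}).
\end{equation}
All limits are taken along this sequence. A \emph{bounded} quantity is bounded along the sequence, by a number which may depend on $d$. We write \emph{whp} for ``with probability tending to $1$''.

All random variables take finitely many values, and we enlarge the probability space freely. Put
$$h(X\mid W)=-\log_D\Pr(X\mid W),$$
the conditional probability being evaluated at the values that $X$ and $W$ actually take. No expectation is taken, so $h(X\mid W)$ is itself a random variable. We write $A\lesssim B$ if $A\leq B+\epsilon$ whp for each $\epsilon>0$, and $A\approx B$ if $A\lesssim B\lesssim A$. The following rules will be used constantly.

\begin{itemize}
\item[(h1)] $h\geq0$ and $h(X,Y\mid W)=h(X\mid W)+h(Y\mid X,W)$. So replacing $X$ by a function of $X$ and $W$ does not increase $h(X\mid W)$.
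\item[(h2)] If $q_w$ is a non-negative function of total mass at most $1$ for each $w$, then $h(X\mid W)\lesssim-\log_Dq_W(X)$. In particular, if $X$ lies whp in a set of size $M$ determined by $W$, then $h(X\mid W)\lesssim\log_DM$.
\item[(h3)] $h(X\mid W,Y)\lesssim h(X\mid W)$, and the two sides are $\approx$ if $h(Y\mid W)\approx0$.
\item[(h4)] If $Z$ is a function of $X$, and also a function of $Y$, then $h(X,Y)+h(Z)\lesssim h(X)+h(Y)$.
\end{itemize}
Rule (h1) is immediate. Rule (h2) is Markov's inequality for $q_W(X)/\Pr(X\mid W)$, whose mean is at most $1$. Rule (h3) follows from (h2) and (h1). Finally, (h4) holds since $h(Y\mid X)\lesssim h(Y\mid Z)=h(Y)-h(Z)$.

\medskip
Let $\theta=1/\log D$. Call a finitely supported measure \emph{non-degenerate} if every proper subflat of the affine span of its support carries at most a proportion $\theta$ of its mass. Then the same holds for every proper linear subspace of the linear span of the support.

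\begin{lemma}\label{pieces}
The support of a finitely supported probability measure $\mu$ on $\R^k$ splits into pieces $E^1,E^2,\ldots$, on each of which $\mu$ is non-degenerate, so that the pieces after the $j$th have total mass at most $(1-\theta^k)^j$.
\end{lemma}
\begin{proof}
Choose a flat $F$ maximising $\theta^{\dim F}\mu(F)$. A proper subflat of $F$ has mass at most $\theta\mu(F)$, and $\mu(F)\geq\theta^k\mu(\R^k)$. Remove the points of $F$ and repeat.
\end{proof}

We may apply this to the law of a random vector $b$ given $W$. In bounded dimension, the index $J$ of the piece containing $b$ is whp at most $D^{o(1)}$. So $h(J)\approx0$, and the law of $b$ given $(W,J)$ is non-degenerate.

\subsection{Counting rich flats}
We use Matou\v sek's simplicial partition theorem \cite{M} in the following form.

\begin{theorem}\label{mat}
Let $A\subset\R^k$ be finite and $2\leq s<|A|$ an integer. Then $A$ can be partitioned into classes of size at least $s$ and less than $2s$, so that every hyperplane meets, without containing, $O_k((|A|/s)^{1-1/k})$ classes.
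\end{theorem}

Given a finite $A\subset \R^k$, an integer $0\leq p\leq k$ and a large $R$, we obtain a partition $\mathcal P(A,p)$ of $A$ with these properties:
\begin{itemize}
\item there are at most $4R$ classes, each being a singleton or of size at most $4|A|/R$;
\item any $p$-flat spanned by points of $A$ meets, without containing, $O_k(R^{p/(p+1)})$ classes.
\end{itemize}
Indeed, if $|A|\leq4R$ take singletons, and if $p=k$ the second property is vacuous. Otherwise project $A$ to $\R^{p+1}$, preserving the affine independence of subsets of size at most $p+2$, and apply Theorem \ref{mat} with $s=\lceil |A|/R\rceil$.

In the rest of this section $a$ is a random point of a real vector space of bounded dimension $k$. The space may depend on a random variable $W$. For each value of $W$, the point $a$ takes at most $D^L$ values, with $L$ bounded.

\begin{proposition}\label{flats}
Let $Y$ be a random variable, $\iota=h(a\mid W)-h(a\mid W,Y)$, and $\eta>0$ a constant. There are random flats $U\subseteq\Pi$, containing $a$, such that

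(i) $\Pi$ lies in the affine span of the support of the law of $a$ given $(W,Y)$, and $h(\Pi\mid W,Y)\approx0$;

(ii) $U$ belongs to a list of boundedly many flats, determined by $(a,W)$;

(iii) $h(a,\Pi\mid W)\lesssim(\dim\Pi+1)\,\iota+h(a\mid U,W)+\eta$.
\end{proposition}

\begin{proof}
Let $A_0$ be the set of points whose probability given $W$ lies in the same dyadic interval as that of $a$. Let $E\subseteq A_0$ consist of those whose probability given $(W,Y)$ also lies in the same dyadic interval as that of $a$. The indices of the two intervals are whp $O(L\log D)$, so by (h3)
$$\log_D|A_0|\approx h(a\mid W),\qquad \log_D|E|\approx h(a\mid W,Y).$$
Apply Lemma \ref{pieces} to the uniform measure on $E$, and let $E_0$ be the piece containing $a$.

Put $\rho=\eta/(k+1)$ and $R=D^\rho$. Given $a\in E_t\subseteq A_t$, let $\Pi_t$ be the affine span of $E_t$, let $p_t=\dim\Pi_t$, and let $A_{t+1}$ be the class of $\mathcal P(A_t,p_t)$ containing $a$.
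\begin{itemize}
\item If $A_{t+1}\subseteq\Pi_t$, stop. Put $T=t$, let $U=\Pi_{T+1}$ be the affine span of $A_{T+1}$, and let $p_{T+1}=\dim U$.
\item Otherwise, apply Lemma \ref{pieces} to the uniform measure on $E_t\cap A_{t+1}$, and let $E_{t+1}$ be the piece containing $a$.
\end{itemize}
The process stops at the latest when $A_{t+1}$ is a singleton, so $T$ is bounded. The flats $\Pi_t$ decrease. With $\Pi=\Pi_0$, claim (i) is clear. Claim (ii) holds since $U$ is determined by $a$, $W$ and the sequence $(p_0,\ldots,p_T)$, which has boundedly many values.

Let $\iota_t=\log_D(|A_t|/|E_t|)\geq0$, so $\iota_0\approx\iota$. Given $W$, $Y$ and the construction up to $E_t$, the point $a$ is uniform on $E_t$ up to a factor of $2$. If $t<T$, then $A_{t+1}$ is one of the $O_k(R^{p_t/(p_t+1)})$ classes that $\Pi_t$ meets without containing, and $E_{t+1}$ is whp among its first $D^{o(1)}$ pieces. Hence $\log_D(|E_t|/|E_{t+1}|)\lesssim\rho\, p_t/(p_t+1)$. Since also $|A_{t+1}|\leq4|A_t|/R$, we get
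$$\iota_{t+1}\lesssim\iota_t-\frac{\rho}{p_t+1}.$$
Therefore, for $t<T$,
\begin{align*}
(p_t+1)\iota_t-(p_{t+1}+1)\iota_{t+1}&\gtrsim(p_t-p_{t+1})\iota_t+\rho\,\frac{p_{t+1}+1}{p_t+1}\\
&\geq(p_t-p_{t+1})\iota_t+\rho-\rho(p_t-p_{t+1}).
\end{align*}
Sum over $t<T$ and use $(p_T+1)\iota_T\geq(p_T-p_{T+1})\iota_T$ to get
\begin{equation}\label{tele}
T\rho+\sum_{t=0}^T(p_t-p_{t+1})\iota_t\lesssim(p_0+1)\iota+k\rho.
\end{equation}

We now specify $(a,\Pi)$, given $W$, in stages. The set $A_0$ and the sequence $(p_0,\ldots,p_T)$ have $h\approx0$. Given these, $(A_1,\ldots,A_{T+1})$ has at most $(4R)^{T+1}$ values, and it determines $\Pi_{T+1}$. Next we specify $\Pi_T,\ldots,\Pi_0$ in turn. Adjoin to $\Pi_{t+1}$ a sample of $p_t-p_{t+1}$ independent uniform points of $A_t$. As $E_t$ is non-degenerate, the resulting span equals $\Pi_t$ with probability at least $((1-\theta)D^{-\iota_t})^{p_t-p_{t+1}}$. By (h2), specifying $\Pi_t$ costs $\lesssim(p_t-p_{t+1})\iota_t$. Finally we specify $a$ within $U$. Altogether
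$$h(a,\Pi\mid W)\lesssim(T+1)\rho+\sum_{t=0}^T(p_t-p_{t+1})\iota_t+h(a\mid U,W),$$
and (iii) follows from \eqref{tele}.
\end{proof}

\subsection{Dot products}
Let $b$ be a random vector in the space dual to that of $a$, and write $a\cdot b$ for the pairing. Say that $b$ is \emph{spanning} if, for each value of $W$, every linear hyperplane has conditional probability at most $\theta$.

\begin{lemma}\label{pair}
Let $a,b$ be conditionally independent given $W$, let $\iota=h(a\cdot b\mid b,W)$, and let $\eta>0$. There are random flats $U\subseteq\Pi$ containing $a$ such that, with $K$ the annihilator of $\vec\Pi$ and $\kappa=\dim K$,
\begin{equation}\label{basic}
h(a\mid W)+h(b\mid W)\lesssim(k+1-\kappa)\,\iota+h(a\mid U,W)+h(b\mid K,W)+\eta.
\end{equation}
Moreover:

(i) $K$ contains $b$, as well as any vector $w$ such that both $w$ and $a\cdot w$ are determined by $W$;

(ii) $h(a\mid\Pi,W)\gtrsim h(a\mid W)-\iota$ and $h(b\mid U,W)\approx h(b\mid W)$;

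(iii) if $b$ is spanning, then $U=\{a\}$ whp.
\end{lemma}
\begin{proof}
Apply Proposition \ref{flats} with $Y=(b,a\cdot b)$. By conditional independence the two meanings of $\iota$ agree. Claim (i) and the first half of (ii) follow from part (i) of the proposition, and the second half of (ii) from its part (ii). For (iii), note that $b$ annihilates $\vec U$, that $U$ is one of boundedly many flats determined by $(a,W)$, and that $\theta\to 0$. Lastly,
$$h(a\mid W)+h(b\mid W)=h(a,b\mid W)\lesssim h(a,\Pi\mid W)+h(b\mid K,W),$$
which gives \eqref{basic}.
\end{proof}

\begin{lemma}\label{dot}
Let $a,b$ be conditionally independent given $W$, with $b$ spanning and $h(a\cdot b\mid W)\lesssim s$ for a constant $s$. Suppose that $W$ determines boundedly many linear functionals $\ell_i$, which whp separate the vectors of the space of $b$, and that $h(\ell_i(b)\mid W)\lesssim s$ for each $i$. Then
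$$h(a\mid W)+h(b\mid W)\lesssim(k+1)s.$$
\end{lemma}
\begin{proof}
Some $\kappa$ of the functionals determine $b$ within $K$, so $h(b\mid K,W)\lesssim\kappa s$. Use \eqref{basic}, with $\iota\lesssim s$ and $\eta$ arbitrarily small.
\end{proof}

\begin{lemma}\label{occ}
Every $k$-flat contains at most $D^{k/2+1+o(1)}$ points of $S$.
\end{lemma}
\begin{proof}
Take a $k$-flat with the most points. By Lemma \ref{pieces}, a proportion $D^{-o(1)}$ of them form a non-degenerate set $E$. Its linear span has dimension at most $k+1$, and the form identifies this span with its dual. Apply Lemma \ref{dot} to two independent uniform points of $E$, with $s=1$, the functionals being the products with a basis chosen from $E$. We get $2\log_D|E|\leq k+2+o(1)$.
\end{proof}

\section{Proof of Theorem \ref{main}}
In proving \eqref{goal} we may assume that $2\beta\geq d-1$. Since $\beta\leq d+1$, we may also assume that $d$ exceeds any given absolute constant.

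\subsection{Finding a measure with few differences}

\begin{lemma}\label{measure}
There is a non-degenerate probability measure $\mu$ on $S$ such that, for independent $x,y$ with law $\mu$,
\begin{equation}\label{mu}
h(x)\gtrsim\beta-O(1/d),\qquad h(x-y)\lesssim d/2+O(1).
\end{equation}
\end{lemma}
\begin{proof}
Within this proof, let $x,y$ be independent and uniform on $S$. Let $y'$ be uniform among the points of $S$ with $x\cdot y'=x\cdot y$, and put $v=y-y'$. The law of the triple is symmetric in $y$ and $y'$. Let
$$\tau=h(x\cdot y\mid x)\lesssim1,\qquad e=h(y)-h(y\mid y')\gtrsim0.$$
Then $h(y\mid x,y')\approx\beta-\tau$ and $h(x,y,y')\approx3\beta-\tau$, so
\begin{equation}\label{iota}
\iota:=h(x)-h(x\mid y,y')\approx\tau-e\lesssim1-e.
\end{equation}

Apply Proposition \ref{flats} in $\R^{d+1}$, with $a=x$, $Y=(y,y')$, $W$ trivial and $\eta=1$. Since $x\cdot v=0$, the vector $v$ lies in $K=\vec\Pi^\perp$. We have $h(x\mid\Pi)\gtrsim\beta-1$, so Lemma \ref{occ} gives $\dim K\leq6$ whp. Similarly, $y$ lies in the flat $y'+\vec U^\perp$, and $h(y\mid x,y',U)\gtrsim\beta-1$. So $\dim U\leq6$ whp, and $h(x\mid U)\lesssim O(1)$. Within $K$, the vector $v$ is determined by its products with at most $\dim K$ points of $S$, and each product has at most $D^2$ values. So $h(v\mid K)\lesssim O(1)$. Hence
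\begin{equation}\label{xv}
h(x,v)\lesssim(d+2)\iota+O(1).
\end{equation}
On the other hand, $h(x,v)\gtrsim h(x,y\mid y')\approx2\beta-\tau\gtrsim d-2$. Thus $\iota\gtrsim1-O(1/d)$, and \eqref{iota} gives $e\lesssim O(1/d)$. As $h(x\mid v)\gtrsim\beta-1$, inequality \eqref{xv} also gives
$$h(v)\lesssim d/2+O(1).$$

We finish with a Balog--Szemer\'edi--Gowers step, as in \cite{Te}. Let $J$ be the index from Lemma \ref{pieces} for the law of $y$ given $y'$, and put $W=(y',J)$. Let $y_1,y_2$ be conditionally independent copies of $y$ given $W$. Then $h(y_i\mid W)\gtrsim\beta-O(1/d)$, so $h(y_1,y_2,y')\gtrsim3\beta-O(1/d)$. Each of the pairs $(y_1,y_2)$ and $(y_1-y',y_2-y')$ determines $y_1-y_2$, and together they determine $(y_1,y_2,y')$. By (h3) and (h4),
$$h(y_1-y_2\mid W)\lesssim2\beta+\big(d+O(1)\big)-3\beta\leq d/2+O(1).$$
Choose a value of $W$ for which the bounds on $h(y_1\mid W)$ and $h(y_1-y_2\mid W)$ hold, up to $o(1)$, with conditional probability $1-o(1)$. Let $\mu$ be the law of $y$ given this value.
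\end{proof}

Let $V$ be the linear span of the support of $\mu$, and $V_0\subseteq V$ the direction space of its affine span. Passing to a subsequence, we assume that $m=\dim V$ and $m_0=\dim V_0\in\{m-1,m\}$ are constant. By \eqref{mu} and Lemma \ref{occ}, $d-O(1)\leq m\leq d+1$. We identify $V$ with its dual by means of the form.

From now on, a \emph{point} is a random vector with law $\mu$. A \emph{chord} is a random vector with the law of the difference of two independent points. These words refer to the law of the vector alone, not to its dependence on other variables. Points satisfy $m/2-O(1)\lesssim h\lesssim m/2+1$, and chords satisfy $h\lesssim m/2+O(1)$.

\subsection{Products of points and chords}

\begin{lemma}\label{tame}
If $w$ is a point or a chord, and $F$ is a random flat containing $w$, then $h(w\mid F)\lesssim\frac12\dim F+O(1)$.
\end{lemma}
\begin{proof}
For points this is Lemma \ref{occ}. For a chord, write $w=x-y$, where $x,y$ are independent points and $(x,y)$ is conditionally independent of $F$ given $w$. Then
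$$h(w\mid F)=h(x,y\mid F)-h(y\mid w)\lesssim h(y)+h(x\mid y+F)-h(y\mid w).$$
Now use $h(y\mid w)=h(x)+h(y)-h(w)\gtrsim h(y)-O(1)$ and the case of points.
\end{proof}

\begin{lemma}\label{crude}
Let each of $a,b$ be a point or a chord. Suppose that they are conditionally independent given $W$, and that $h(a\mid W)$ and $h(b\mid W)$ are $\gtrsim m/2-\lambda$, where $\lambda\geq1$. Then
$$h(a\cdot b\mid b,W)\gtrsim1-O(\lambda/m).$$
\end{lemma}
\begin{proof}
Apply Lemma \ref{pair} in $V$, with $\eta=1$. The product $a\cdot b$ has at most $D^4$ values, so $\iota\lesssim4$. We have $a\in\Pi$ and $b\in\vec U^\perp$. By Lemma \ref{pair}(ii) and Lemma \ref{tame}, both of these flats have codimension $O(\lambda)$ whp. That is, $\kappa$ and $\dim U$ are $O(\lambda)$. By Lemma \ref{tame} again, \eqref{basic} becomes $m-2\lambda\lesssim(m+1)\iota+O(\lambda)$.
\end{proof}

The next lemma says that the dot products are nearly closed under addition.

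\begin{lemma}\label{sums}
Let each of $\xi_1,\ldots,\xi_n$, with $n$ fixed, be distributed as the product of two independent points. Whatever their joint law, and for any fixed signs,
$$h(\pm\xi_1\pm\cdots\pm\xi_n)\lesssim1+O(n/m).$$
\end{lemma}
\begin{proof}
Take independent points $x,x',y,y'$, and put $u=x'-x$, $v=y'-y$. The variable $W=(u,v,x\cdot v,u\cdot y)$ determines
$$\delta=x'\cdot y'-x\cdot y=x\cdot v+u\cdot y+u\cdot v.$$
Given $W$, the points $x$ and $y$ are independent. Moreover,
$$h(x\mid W)\gtrsim h(x)+h(x')-h(u)-2\gtrsim m/2-O(1),$$
and similarly for $y$. Lemma \ref{crude} gives $h(x\cdot y\mid\delta)\gtrsim1-O(1/m)$, while $h(\delta,x\cdot y)\lesssim2$. So independent copies $\zeta,\zeta_1,\zeta_2,\ldots$ of $x\cdot y$ satisfy
\begin{equation}\label{doub}
h(\zeta)\gtrsim1-O(1/m),\qquad h(\zeta-\zeta_1)\lesssim1+O(1/m).
\end{equation}

For independent real $X,Y,Z$, rule (h4) applied to $(X+Y,Z)$ and $(X,Y+Z)$ gives the Kaimanovich--Vershik inequality
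$$h(X+Y+Z)\lesssim h(X+Y)+h(Y+Z)-h(Y).$$
Also $h(X)\lesssim h(X+Y)$, by (h3). Taking $(X,Y,Z)=(\zeta_1,-\zeta,\zeta_2)$, we get $h(\zeta_1+\zeta_2)\lesssim1+O(1/m)$. Induction on $n$, with $Y=\zeta$, then gives
$$h\Big(\sum\pm\zeta_i\Big)\lesssim h\Big(\zeta+\sum\pm\zeta_i\Big)\lesssim1+O(n/m).$$
Finally, take the $\zeta_i$ independent of the $\xi_i$. The sum $\sum\pm\xi_i$ is determined by $(\xi_i)_i$, and also by $\sum\pm\zeta_i$ together with $(\xi_i-\zeta_i)_i$. These data jointly determine all the $\xi_i$ and $\zeta_i$. So (h4) gives
$$h\Big(\sum\pm\xi_i\Big)\lesssim h\Big(\sum\pm\zeta_i\Big)+\sum\big(h(\xi_i-\zeta_i)-h(\zeta_i)\big),$$
and \eqref{doub} completes the proof.
\end{proof}

In particular, if $a$ and $b$ are independent, and each is a point or a chord, then
\begin{equation}\label{prod}
h(a\cdot b)\lesssim1+O(1/m).
\end{equation}

\subsection{Chords in a subspace}
Put $r=\lfloor m^{1/3}\rfloor$, so that $r^2/m\leq1/r$. The term $h(b\mid K,W)$ in \eqref{basic} must now be bounded with an error much less than $1$.

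\begin{lemma}\label{pack}
Let $b_1,\ldots,b_l$, with $1\leq l\leq2r$, be chords such that $h(b_i\mid b_1,\ldots,b_{i-1})\gtrsim m/2-O(1)$ for each $i$. Let $K\subseteq V$ be a random subspace containing all of them, whose dimension $\kappa$ is $O(r)$ whp. Then
$$h(b_l\mid K)\lesssim\kappa-l+O(1/r).$$
\end{lemma}
\begin{proof}
Let $x$ be a point independent of everything else, and put
$$\Phi=h(x\cdot b_1,\ldots,x\cdot b_l\mid b_1,\ldots,b_l).$$
Expand $\Phi$ by the chain rule. To the $i$th term apply Lemma \ref{crude}, conditioning on $b_j$ and $x\cdot b_j$ for $j<i$, with $\lambda=O(r)$. This gives
\begin{equation}\label{Phi}
\Phi\gtrsim l\big(1-O(r/m)\big)\geq l-O(1/r).
\end{equation}

Write $b=b_l$. Let $W=(K,J)$, where $J$ is the index from Lemma \ref{pieces} for the law of $b$ given $K$. Let $F\subseteq K$ be the direction space of the affine span of the law of $b$ given $W$, and let $f=\dim F$. Denote by $\pi(x)\in F^*$ the functional $w\mapsto x\cdot w$ on $F$. Choose $s=1+O(r/m)$ to bound the right-hand side in Lemma \ref{sums} for all $n\leq4r$.

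All the $b_i$ lie in the span of $F$ and at most $\kappa-f$ of them. Hence, by \eqref{prod},
\begin{equation}\label{Phi2}
\Phi\lesssim h(\pi(x)\mid W)+(\kappa-f)s.
\end{equation}

Take conditionally independent copies $b^{(0)},\ldots,b^{(r)}$ of $b$ given $W$; each is a chord. Take further independent points $x^{(1)},\ldots,x^{(r)},z_1,\ldots,z_m$. We apply Lemma \ref{dot} in dimension $rf$ to the vectors
$$\big(\pi(x^{(i)})\big)_{i=1}^r\in(F^*)^r,\qquad\big(b^{(i)}-b^{(0)}\big)_{i=1}^r\in F^r,$$
conditioning on $(W,b^{(0)},z_1,\ldots,z_m)$. Let us check its hypotheses. The two vectors are conditionally independent. The second is spanning, because its components are conditionally independent and non-degenerate in $F$. Their product $\sum_i x^{(i)}\cdot(b^{(i)}-b^{(0)})$ is a signed sum of $4r$ variables as in Lemma \ref{sums}, so it has $h\lesssim s$. The $z_j$ span $V$ whp, so the products of the $z_j$ with the $r$ components separate the vectors of $F^r$. Each of these products has $h\lesssim s$ too. We conclude that
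$$\sum_{i=1}^r\Big(h(\pi(x^{(i)})\mid W)+h(b^{(i)}\mid W)\Big)\lesssim(rf+1)s.$$
Given $W$, the summands are independent and identically distributed. If one of them exceeds $(f+1/r)s+\epsilon$ with conditional probability $q$, then all do with conditional probability $q^r$. So $q\to0$ in probability, that is
$$h(\pi(x)\mid W)+h(b\mid W)\lesssim(f+1/r)s.$$
Together with \eqref{Phi2} this gives $h(b\mid K)\lesssim(\kappa+1/r)s-\Phi$. It remains to use \eqref{Phi} and $\kappa(s-1)=O(1/r)$.
\end{proof}

\subsection{Conclusion of the proof}
Take independent points $x_0,\ldots,x_r,y_0,\ldots,y_r$. Put
$$u_0=x_0,\quad v_0=y_0,\qquad u_i=x_i-x_0,\quad v_i=y_i-y_0\quad(1\leq i\leq r).$$
We order the indices as $1,2,\ldots,r,0$, and write $u_{<i}$ for the list of vectors preceding $u_i$ in this order. Thus $u_{<0}=(u_1,\ldots,u_r)$. Let
$$\alpha_i=h(u_i\mid u_{<i}),\qquad\gamma_j=h(v_j\mid v_{<j}).$$
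By the chain rule and \eqref{mu},
\begin{equation}\label{alpha}
\sum_{i=0}^r\alpha_i=\sum_{i=0}^rh(x_i)\gtrsim(r+1)\big(\beta-O(1/d)\big).
\end{equation}
For $i\geq1$ we have $h(x_i)\lesssim\alpha_i\lesssim h(u_i)$, so $|\alpha_i-m/2|\lesssim O(1)$. Consequently $m/2-O(r)\lesssim\alpha_0\lesssim m/2+1$. The same holds for the $\gamma_j$.

The following lemma is where the curvature enters.

\begin{lemma}\label{entry}
For $0\leq i\leq r$ and $1\leq j\leq r$, let $W_{ij}=(u_{<i},\,v_{<j},\,u_i\cdot v_{<j})$ and $\iota_{ij}=h(u_i\cdot v_j\mid v_j,W_{ij})$. Put $l_0=r$, and $l_i=0$ for $i\geq1$. Then
$$m\,\iota_{ij}\gtrsim\alpha_i+\gamma_j+l_i-O(1/r).$$
\end{lemma}
\begin{proof}
Write $W=W_{ij}$ and $\iota=\iota_{ij}$. The $u$'s are independent of the $v$'s. So $u_i$ and $v_j$ are conditionally independent given $W$, and $h(v_j\mid W)=\gamma_j$. By \eqref{prod},
$$h(u_i\mid W)\gtrsim\alpha_i-(j-1)-O(1/r).$$
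Lemma \ref{crude} and \eqref{prod} then give
\begin{equation}\label{near}
|1-\iota|\lesssim O(r/m).
\end{equation}

Let $a\in V_0^*$ be the functional $w\mapsto u_i\cdot w$ on $V_0$. If $m_0=m$, it determines $u_i$. If $m_0=m-1$, then a fresh independent point $z$ lies outside $V_0$, and $u_i$ is determined by $a$, $z$ and $u_i\cdot z$. In either case, by \eqref{prod},
\begin{equation}\label{aW}
h(a\mid W)\gtrsim\alpha_i-(j-1)-(m-m_0)-O(1/r).
\end{equation}

Apply Lemma \ref{pair} to $a$ and $b=v_j\in V_0$, with $k=m_0$ and $\eta=1/r$. The vector $b$ is spanning, because $y_j$ is independent of $(W,y_0)$ and $\mu$ is non-degenerate. So $U=\{a\}$ whp. The vector $u_i$ lies in the preimage of $\Pi$ in $V$, a flat of dimension $m-\kappa$, and $h(u_i\mid\Pi)\gtrsim m/2-O(r)$ by Lemma \ref{pair}(ii). So $\kappa=O(r)$ whp, by Lemma \ref{tame}.

By Lemma \ref{pair}(i), $K$ contains $v_1,\ldots,v_j$. \emph{If $i=0$, it also contains $u_1,\ldots,u_r$.} Indeed, these vectors are then part of $W$, and the equation $x_t\cdot x_t=x_0\cdot x_0$ says that
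$$x_0\cdot u_t=-\tfrac12\,u_t\cdot u_t\qquad(1\leq t\leq r).$$
Apply Lemma \ref{pack} to these $l_i+j$ chords, with $v_j$ last. It gives
$$h(b\mid K,W)\lesssim\kappa-l_i-j+O(1/r).$$
Substituting this and \eqref{aW} into \eqref{basic}, we obtain
\begin{align*}
\alpha_i+\gamma_j+l_i&\lesssim(m_0+1-\kappa)\,\iota+(m-m_0+\kappa-1)+O(1/r)\\
&=m\,\iota+(m-m_0+\kappa-1)(1-\iota)+O(1/r).
\end{align*}
By \eqref{near}, the middle term is $\lesssim O(r^2/m)=O(1/r)$.
\end{proof}

Consider the matrix $M=(u_i\cdot v_j)_{0\leq i,j\leq r}$. It is determined by the matrix $(x_i\cdot y_j)$, each of whose entries has at most $D$ values. So
\begin{equation}\label{upper}
h(M)\lesssim(r+1)^2.
\end{equation}
Expand $h(M)$ by the chain rule, revealing the entries in three groups.

First reveal the entries with $j\geq1$, row by row, in our order. Those preceding $u_i\cdot v_j$ are determined by $W_{ij}$ and $v_1,\ldots,v_r$. As the $u$'s and $v$'s are independent, the corresponding term is $\gtrsim\iota_{ij}$, and Lemma \ref{entry} applies.

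Next reveal $u_i\cdot v_0$ for $i=1,\ldots,r$. The preceding entries are determined by $v_{<0}$, $u_{<i}\cdot v_0$ and all the $u$'s. By Lemma \ref{entry} with the roles of $u$ and $v$ exchanged, $m$ times the corresponding term is $\gtrsim\alpha_i+\gamma_0+r-O(1/r)$.

Last comes $x_0\cdot y_0$. All other entries are determined by $u_{<0}$, $v_{<0}$, $x_0\cdot v_{<0}$ and $u_{<0}\cdot y_0$. Given these, $x_0$ and $y_0$ are independent, and each has $h\gtrsim m/2-O(r)$. By Lemma \ref{crude}, $m$ times the last term is $\gtrsim m-O(r)\gtrsim\alpha_0+\gamma_0-O(r)$.

Exactly $2r$ entries have gained the extra summand $r$. Adding up, and using \eqref{upper} and \eqref{alpha},
$$m(r+1)^2\gtrsim\sum_{i,j=0}^r(\alpha_i+\gamma_j)+2r^2-O(r)\gtrsim2(r+1)^2\big(\beta-O(1/d)\big)+2r^2-O(r).$$
Hence $2\beta\leq m-2+O(1/r)$. Since $m\leq d+1$ and $r\gg d^{1/3}$, this is \eqref{goal}, and Theorem \ref{main} is proved. \qed

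\section*{Appendix. The lattice examples}
Both examples are standard. On $\{1,\ldots,B\}^{d+1}$ the Euclidean dot product takes at most $(d+1)B^2$ values. So some sphere centred at the origin contains at least $B^{d-1}/(d+1)$ of these points, and they determine at most $(d+1)B^2$ distances.

In the upper half-space model of $\Hy^d$, take the $B^{d-1}$ points $(n,1)$ with $n\in\{1,\ldots,B\}^{d-1}$. The hyperbolic cosine of the distance between two of them is $1+\|n-n'\|^2/2$, which takes at most $dB^2$ values.

Passing to subsets, we get $N$-point sets with $O_d(N^{2/(d-1)})$ distances in both spaces, for every $N$.

\end{document}
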